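# The bandwidth theorem in random graphs with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Lee and Sudakov proved a bandwidth theorem for subgraphs of $G(n,p)$ with $p$ constant. Allen, Böttcher, Ehrenmüller and Taraz extended it to $p\ge C(\log n/n)^{1/\Delta}$, where $\Delta$ bounds the degrees of the embedded graph. For every $\Delta\ge4$ we prove the same spanning statement for $p\ge n^{-2/(\Delta+3)}(\log n)^{O(1)}$, and we show that this exponent is best possible. Down to $p=n^{-2/(\Delta+2)+o(1)}$ we determine, up to a polylogarithmic factor, how many vertices may have to be left uncovered.

## 1. Introduction

A graph has *bandwidth* at most $b$ if its vertices can be ordered so that the ends of every edge are at most $b$ positions apart. Let $\mathcal H_n(r,\Delta,\beta)$ be the class of $r$-colourable graphs with at most $n$ vertices, maximum degree at most $\Delta$ and bandwidth at most $\beta n$. An *$(r,\gamma)$-subgraph* of $G(n,p)$ is a spanning subgraph with minimum degree at least $(1-1/r+\gamma)pn$.

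### Known results

The bandwidth theorem of Böttcher, Schacht and Taraz [6] says that for $p=1$ and small $\beta$, every $(r,\gamma)$-subgraph contains every $H\in\mathcal H_n(r,\Delta,\beta)$. Huang, Lee and Sudakov [14] extended this to constant $p$, provided $H$ has enough vertices that lie in no triangle. Such a condition is needed, since one can destroy all triangles at $\Omega(p^{-2})$ vertices [5, 14]. The best previous extension of their theorem is the following.

**Theorem A** (Allen, Böttcher, Ehrenmüller, Taraz [1, Theorem 6]). *For all $r,\Delta\ge2$ and $\gamma>0$ there are $\beta,C>0$ such that if $p\ge C(\log n/n)^{1/\Delta}$, then a.a.s. every $(r,\gamma)$-subgraph of $G(n,p)$ contains every $n$-vertex $H\in\mathcal H_n(r,\Delta,\beta)$ having at least $Cp^{-2}$ vertices in no triangle.*

The authors of [1] did not expect this bound on $p$ to be optimal. The later resilience theorems [2, 4] need the same bound. For $D$-degenerate $H$, [1] also gives a version for $p\ge C(\log n/n)^{1/(2D+1)}$.

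A new container theorem of Campos and Cheng [7] has recently led to the exponent $2/(\Delta+2)$ in two related problems. One is spanning universality of $G(n,p)$ itself, with no edges deleted [9]. The other is the Ramsey problem for graphs on $cn$ vertices, with $c$ small [8].

### New results

**Theorem 1.** *For all $r\ge2$, $\Delta\ge4$ and $\gamma>0$ there are $\beta,C,K>0$ such that if*
$$p\ge n^{-2/(\Delta+3)}(\log n)^K,$$
*then a.a.s. every $(r,\gamma)$-subgraph of $G(n,p)$ contains every $n$-vertex $H\in\mathcal H_n(r,\Delta,\beta)$ having at least $Cp^{-2}$ vertices in no triangle.*

This improves the range of Theorem A by a power of $n$ for every $\Delta\ge4$, with no further assumption on $H$. To show that the exponent is optimal, put
$$s^*=n^{2-\Delta}p^{1-\binom{\Delta+1}2}=p^{-2}\big(np^{(\Delta+3)/2}\big)^{2-\Delta}.$$

**Proposition 2.** *For $\Delta\ge3$ there is $K$ such that if $n^{-2/(\Delta+2)}\le p\le n^{-2/(\Delta+3)}$, then a.a.s. $G(n,p)$ has a spanning subgraph of minimum degree $(1-o(1))pn$ in which at least $s^*/(\log n)^K$ vertices lie in no $K_{\Delta+1}$.*

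Let $H$ consist of disjoint copies of $K_{\Delta+1}$ and $Cp^{-2}+O(1)$ isolated vertices. For $r>\Delta$ and $\gamma<1/r$, this $H$ shows that Theorem 1 fails when $p$ is a suitable polylogarithmic factor below $n^{-2/(\Delta+3)}$. It also shows that the exponent in Theorem A is already optimal for $\Delta=3$. We do not claim optimality of the logarithmic factor, or of the exponent when $r\le\Delta$.

**Theorem 3.** *Let $r\ge2$, $\Delta,D\ge3$ and $\gamma,\eta>0$. There are $\beta,C,K>0$ such that a.a.s. every $(r,\gamma)$-subgraph of $G(n,p)$ contains every $H\in\mathcal H_n(r,\Delta,\beta)$ in each of the following cases:*

- *(a) $p\ge n^{-2/(\Delta+2)}(\log n)^K$ and $v(H)\le n-Cp^{-2}-s^*(\log n)^K$;*
- *(b) $p\ge n^{-1/D+\eta}$, $H$ is $D$-degenerate, and $v(H)\le n-Cp^{-2}$.*

Both error terms in (a) are necessary, the second up to its logarithmic factor. For $K_{\Delta+1}$-tilings below the range of Theorem A, the previous bound on the number of uncovered vertices was $O(p^{-(\Delta+2)/2})$, due to Nenadov and Škorić [16]. The exponent in (b) is optimal, by a first moment bound for the $D$-th power of a path.

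### Method

As in [9], we fix a sparse subgraph $G_0$ and apply the Campos–Cheng theorem to copies of $H$ with their $G_0$-edges removed. This replaces the host graph by a dense graph $J$ with a family of forbidden subgraphs. As in [1, 14], the vertices that behave badly are covered first.

There are two main new tools. Lemma 6 is a spanning blow-up lemma that avoids forbidden configurations of arbitrary size. Lemma 7 counts small graphs lying partly in a random graph and partly in an *adversarial dense* graph.

## 2. Tools

Throughout, $n$ is large, $V=[n]$, and we omit inessential roundings. We write $J(A)$ for the common neighbourhood of a set $A$ in a graph $J$, and $N^j[x]$ for the ball of radius $j$ about $x$ in $H$. We write $a\lesssim b$ if $a\le b(\log n)^{O(1)}$, with an exponent depending only on $\Delta$ and $\eta$.

A pair $(A,B)$ is *$(\varepsilon,d)$-dense* if all $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\ge\varepsilon|A|$ and $|B'|\ge\varepsilon|B|$ span density at least $d$. In that case, for each such $B'$, fewer than $\varepsilon|A|$ vertices of $A$ have fewer than $d|B'|$ neighbours in $B'$.

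We use the following known results.

**(T1)** [7, Theorem 1.1] Let $\mathcal K$ be a hypergraph on $N$ vertices and let $0<q<\delta<1/2$. Every independent set $I$ lies in a *container* determined by a subset of $I$ of size $O(qN(\log N)^2/\delta)$. For each container there is a family $\mathcal F$ of nonempty sets with $\sum_{F\in\mathcal F}q^{|F|}\le\delta qN$, such that every edge of $\mathcal K$ inside the container contains a member of $\mathcal F$.

**(T2)** [17, Corollary 3.6, including its assertion for sparse sets] For all $k$ and $\varepsilon>0$ there is $h$ with the following property. Let $0<\tau\le1/h$. Let $\mathcal K$ be a $k$-uniform hypergraph on $N$ vertices in which every $j$-set, $2\le j\le k$, lies in at most $\tau^{j-1}e(\mathcal K)/(hN)$ edges. Then every set $I$ spanning at most $\tau^ke(\mathcal K)/h$ edges lies in a container spanning at most $\varepsilon e(\mathcal K)$ edges. The container is determined by a *fingerprint*: a sequence of at most $h$ subsets of $I$, each of size at most $h\tau N$. (The case $k=1$ is trivial.)

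**(T3)** [6, Lemma 6] For all $r,\gamma$ there is $d>0$ such that for every $\varepsilon>0$ there is $k_0$ with the following property. Every large $n$-vertex graph of minimum degree at least $(1-1/r+\gamma)n$ has a partition into clusters $V_a$, $a\in[k]\times[r]$, with $k\le k_0$, and a graph $R$ on $[k]\times[r]$, as follows. We call the sets $\{i\}\times[r]$ *rows*.

- All clusters have size at least $n/(2kr)$, and sizes in a row differ by at most one.
- $\delta(R)>(r-1)k$, and $(i,j)(i',j')\in E(R)$ whenever $|i-i'|\le1$ and $j\ne j'$.
- $(V_a,V_b)$ is $(\varepsilon,d)$-dense for all $ab\in E(R)$.
- Each vertex has at least $d|V_b|$ neighbours in every other cluster $V_b$ of its row.

**(T4)** [11, Corollary 3.8] For all $d,\varepsilon_1>0$ there is $\varepsilon>0$ such that uniformly random subsets, of large sizes $w_1,w_2$, of an $(\varepsilon,d)$-dense pair form an $(\varepsilon_1,d/2)$-dense pair with probability at least $1-2^{-\min(w_1,w_2)}$.

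**(T5)** (Local lemma, see [13].) Given finitely many independent finite random variables, a *pattern* $P$ prescribes the values of $|P|$ of them. Let $\mathcal A$ be a family of nonempty patterns. Suppose that, for each variable, the sum of $2^{|P|}\Pr(P)$ over the $P\in\mathcal A$ using it is at most $1/2$. Then with positive probability no member of $\mathcal A$ occurs. Conditional on this, every pattern $Q$ has probability at most $2^{|Q|}\Pr(Q)$.

We also use that for fixed $B\ge1$ and $pN\to\infty$,
$$\sum_{j\le\zeta pN}\binom Nj(Bp)^j\le e^{\zeta'pN},\qquad\text{where }\zeta'\to0\text{ as }\zeta\to0.\tag{1}$$

**Lemma 4.** *Fix $\xi>0$ and let $p\ge n^{-2/5}$. A.a.s. $G(n,p)$ has the following properties.*

- *(a) All degrees are $(1+o(1))pn$, and all codegrees are at most $2p^2n$.*
- *(b) For every $A\subseteq V$, all but at most $p^{-1}\log n$ vertices have at most $p|A|+\xi pn$ neighbours in $A$.*
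- *(c) For every graph $T$ with at most $\Delta^2+1$ vertices and every $W_0\subseteq V(T)$, the number of embeddings of $T$ with prescribed values on $W_0$ is*
$$\lesssim\max_{W_0\subseteq W\subseteq V(T)}n^{v(T)-|W|}p^{e(T)-e(T[W])}.$$

*Proof.* Part (a) is Chernoff's bound. In (b), a given set of $p^{-1}\log n$ vertices fails for a given $A$ with probability $e^{-\Omega(n\log n)}$, and there are at most $4^n$ choices.

For (c), ignore the edges inside $W_0$, let $M$ be the maximum, and let $j=\lceil\log n\rceil$. Condition on the presence of fewer than $j$ given extensions. Classify a further extension by the set $W$ of vertices it sends to prescribed or already used vertices. The conditional expected number of extensions is then at most $(2jv(T))^{v(T)}M$. Hence the $j$-th moment is at most the $j$-th power of this quantity. Markov's inequality and a union bound finish the proof. ∎

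*Proof of Proposition 2.* We use a deletion argument, as in [5, 14, 16]. Fix $S\subseteq V$ of size $s^*/(\log n)^K$. Delete every edge that lies in a $K_{\Delta+1}$ together with a third vertex belonging to $S$. No remaining $K_{\Delta+1}$ meets $S$.

By the moment argument just given, a.a.s. for every $v$ the number of copies of $K_{\Delta+1}$ containing $v$ and another vertex of $S$ is
$$\lesssim |S|n^{\Delta-1}p^{\binom{\Delta+1}2}+\max_{2\le w\le\Delta+1}n^{\Delta+1-w}p^{\binom{\Delta+1}2-\binom w2}.$$
The first term is $pn/(\log n)^K$. By log-convexity in $w$, the second is $\max(n/s^*,1)\le p^2n$. So for large $K$ every vertex loses $o(pn)$ edges. ∎

## 3. A common generalisation

**Theorem 5.** *For all $r,\Delta\ge2$ and $\gamma,\eta\in(0,1/2)$ there are $\beta,C,K_0>0$ with the following property. Put*
$$\lambda=(\log n)^{K_0},\qquad q=p/\lambda^6,\qquad\mu(F)=n^{v(F)}q^{e(F)}.$$
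*Suppose $n^{-2/5}\le q\le p\le n^{-\eta}$ and $p^{-2}\le s\le n$. Then a.a.s. every $(r,\gamma)$-subgraph of $G(n,p)$ contains every $n$-vertex $H\in\mathcal H_n(r,\Delta,\beta)$ such that:*

- *(H1) $\mu(F)\ge n^{\eta v(F)}$ for all $F\subseteq H$;*
- *(H2) $\mu(F)\ge qn^3/s$ for all $F\subseteq H$ with $v(F)\ge4$;*
- *(H3) either (a) $H$ has at least $Cs$ isolated vertices, or (b) $\Delta\ge4$, $q\ge n^{-2/(\Delta+3)}$, $s=p^{-2}$, and $H$ has at least $Cs$ vertices in no triangle.*

We call the vertices in (H3) *anchors*. The hypotheses imply
$$\mu(F)\ge qn^2\quad\text{for all }F\subseteq H\text{ with }v(F)\ge2.\tag{2}$$

*Proof of Theorems 1 and 3.* Add isolated vertices so that $v(H)=n$. Take $\eta\le1/(10\Delta)$, decreasing the given $\eta$ in Theorem 3 if necessary. For $p>n^{-\eta}$ apply Theorem A. Otherwise we apply Theorem 5, taking $K$ large in terms of $K_0$. Condition (H1) follows from $e(F)\le\Delta v(F)/2$, or from $e(F)\le Dv(F)$ in Theorem 3(b). It remains to check (H2) for $F$ with $v\ge4$ vertices and $e$ edges.

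For Theorem 1, use $e\le\binom v2$ if $v\le\Delta+1$, and $e\le\Delta v/2$ otherwise. Both give $e-3\le(\Delta+3)(v-3)/2$. Hence
$$\mu(F)\ge q^3n^3\big(nq^{(\Delta+3)/2}\big)^{v-3}\ge\lambda^{12}q^3n^3=qn^3p^2,$$
which is (H2) with $s=p^{-2}$. For Theorem 3(b), use $e-3\le D(v-3)$ in the same way.

For Theorem 3(a), take $s=p^{-2}+qn^3/\mu(K_{\Delta+1})=p^{-2}+s^*\lambda^{O(1)}$. The same two bounds on $e$, together with log-concavity of $\mu(K_v)$ in $v$, give $\mu(F)\ge\min(\mu(K_4),\mu(K_{\Delta+1}))$. If $nq^3\ge\lambda^{12}$, then $\mu(K_4)\ge qn^3p^2$. Otherwise $nq^4\le1$, and so $\mu(K_4)\ge\mu(K_{\Delta+1})$. In both cases (H2) holds. ∎

## 4. A blow-up lemma with forbidden configurations

The next lemma extends the blow-up lemma [15]; compare the rainbow version [12]. An almost-spanning statement of this type is proved by inductive counting in [8, Proposition 3.2]. We combine inductive counting with switchings.

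Let $R$ be a graph on $[k]\times[r]$ whose rows are cliques. Let $J$ be a graph partitioned into sets $V_a$, $a\in V(R)$, of sizes $m_a$. Let $H$ have maximum degree at most $\Delta$, and let $f:H\to R$ be a homomorphism whose classes $W_a=f^{-1}(a)$ have sizes $m_a$. Each $x\in V(H)$ has a list $I_x\subseteq V_{f(x)}$.

Call $x$ *plain* if every $y\in N^2[x]$ has $I_y=V_{f(y)}$ and has $f(y)$ in the row of $f(x)$. All partial maps in this section send each $W_a$ into $V_a$, and we view them as sets of pairs.

**Lemma 6.** *For all $r,\Delta\ge2$ and $d\in(0,1)$ there are $M,\varepsilon>0$ such that the following holds for every $k$ and all sufficiently large $m_a$. Suppose that:*

1. *$(V_a,V_b)$ is $(\varepsilon,d)$-dense for all $ab\in E(R)$;*
2. *if $a\ne b$ lie in one row, then $m_a\le2m_b$ and every vertex of $V_a$ has at least $dm_b$ neighbours in $V_b$;*
3. *$|I_x|\ge dm_{f(x)}$ for all $x$, and at most $\varepsilon m_a$ vertices of each $W_a$ are not plain.*

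*For a partial injection $P$ put $\omega(P)=\prod_{(x,v)\in P}M/m_{f(x)}$. Let $\mathcal B$ be a family of nonempty partial injections such that, for each vertex of $H$ or $J$, the members using it have total $\omega$-weight at most $\varepsilon$. Then there is an embedding $\phi:H\to J$, with $\phi(x)\in I_x$ for all $x$, that contains no member of $\mathcal B$.*

*Proof.* Put
$$\delta=d^{\Delta+1}/2,\qquad\theta=\delta/(10r\Delta^2),\qquad c=\tfrac18(\delta^3/4)^{\Delta^2+1},\qquad M=\mathrm e/c^2,$$
and let $\varepsilon$ be sufficiently small in terms of these.

Call a partial map $\psi$, not necessarily injective, *valid* if it respects the lists, sends edges to edges, and satisfies
$$|I_y\cap J(\psi(A))|\ge d^{|A|+1}m_{f(y)}\quad\text{for all }y\in V(H)\text{ and }A\subseteq N(y)\cap\operatorname{dom}\psi.$$
Restrictions of valid maps are valid. For valid $\psi$, let $C_\psi(x)$ be the set of $v\in V_{f(x)}$ such that setting, or resetting, $\psi(x)=v$ keeps $\psi$ valid. This set depends only on $\psi$ restricted to $N^2[x]\setminus\{x\}$. By hypothesis 1, it contains all but $\Delta2^\Delta\varepsilon m_{f(x)}$ vertices of $I_x\cap J(\psi(N(x)\cap\operatorname{dom}\psi))$. In particular $|C_\psi(x)|\ge\delta m_{f(x)}$.

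For $Z\subseteq V(H)\sqcup V(J)$ and a bijection $\phi$, let $\phi[Z]$ consist of the pairs of $\phi$ with both entries in $Z$. Let $\Omega(Z)$ be the set of class-respecting bijections $\phi$ for which $\phi[Z]$ is valid and contains no member of $\mathcal B$. Since $\Omega(\emptyset)\ne\emptyset$, it suffices to prove
$$|\Omega(Z\cup\{z\})|\ge c|\Omega(Z)|\qquad\text{for all }Z\text{ and }z\notin Z.\tag{3}$$
We use induction on $|Z|$. Let $\phi$ be uniform in $\Omega(Z)$.

*Spreadness.* We claim that every partial injection $P$ satisfies
$$\Pr(P\subseteq\phi)\le\omega(P).\tag{4}$$
This uses the argument of Erdős and Spencer [10]. Let $Z'$ be $Z$ minus the vertices used by $P$. For any injection $P'$ with the same domain, fix a class-preserving permutation $\pi$ of $V(J)$, supported on $\operatorname{im}P\cup\operatorname{im}P'$, with $\pi P=P'$. If $\phi\supseteq P$, then $\pi\phi\supseteq P'$ and $(\pi\phi)[Z']\subseteq\phi[Z']$. So $P'$ has at least as many extensions in $\Omega(Z')$ as $P$ has.

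There are at least $\prod_{(x,v)\in P}(m_{f(x)}/\mathrm e)$ choices of $P'$. Also $\Omega(Z)\subseteq\Omega(Z')$, and $|\Omega(Z')|\le c^{-2|P|}|\Omega(Z)|$ by induction. This gives (4).

*Typical bijections.* Write $C(x)=C_{\phi[Z]}(x)$. Call $\phi$ *typical* if, for all $a$ and all $D\subseteq V_a$ with $|D|\ge\theta m_a$, all but $2\theta m_a$ vertices $x\in W_a$ satisfy $|C(x)\cap D|\ge\delta|D|$.

A plain $x$ violating this inequality has $|D\cap J(\phi(N(x)))|<d^\Delta|D|$. By hypothesis 1, at most a $\Delta\varepsilon$ fraction of the maps on $N(x)$ have this property. Among any $\theta m_a$ vertices, at least $\theta m_a/\Delta^2$ have disjoint neighbourhoods. So by (4), $\phi$ is atypical with probability at most
$$\sum_a4^{m_a}(\Delta\varepsilon M^\Delta)^{\theta m_a/\Delta^2}\le\tfrac12.$$

Call $w\in V_a$ *popular* if $w\in C(x)$ for at least $\delta m_a/2$ vertices $x\in W_a$. If $\phi$ is typical, double counting shows that fewer than $\theta m_a$ vertices of $V_a$ are unpopular.

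*The switching.* Let $(x,v)$ be the pair of $\phi$ containing $z$, and let $a=f(x)$. Choose $x'\in W_a$ uniformly, and list $\{x\}\cup(N^2[x']\setminus\{x'\})$ as $y_1,\dots,y_h$, where $h\le\Delta^2+1$. Choose $y_i',y_i''$ uniformly from the class of $y_i$. Abort unless $x$, $x'$ and all the $y_i',y_i''$ are pairwise at distance at least $5$.

Swap the images of $x$ and $x'$, and let $w_i$ be the resulting image of $y_i$. Then, for each $i$, set
$$y_i\mapsto\phi(y_i'),\qquad y_i'\mapsto\phi(y_i''),\qquad y_i''\mapsto w_i.$$
The result is $\phi'=\phi\pi$, where $\pi$ moves at most $4\Delta^2$ vertices and has a distribution depending only on $x$.

Suppose $\phi$ is typical. With probability at least $1/2$, the vertex $x'$ is plain and far from $x$, and all of $\phi(N^2[x'])$ is popular. Then every $w_i$ is popular. Obtain $\psi$ from $\phi[Z]$ by erasing $N^2[x']$ and setting $\psi(x')=v$. This map is valid by hypothesis 2.

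Now make the three assignments for $i=1,\dots,h$ in turn, updating $\psi$. Let $m=m_{f(y_i)}$ and $D=\{\phi(y):w_i\in C(y)\}$, so $|D|\ge\delta m/2$. At least $(\delta-2\theta)m$ choices of $y_i'$ satisfy both $\phi(y_i')\in C_\psi(y_i)$ and $|C(y_i')\cap D|\ge\delta^2m/2$. For each of them take any $y_i''$ with $\phi(y_i'')\in C(y_i')\cap D$.

At least $\delta^3m^2/4$ of these pairs respect the distance condition. For those pairs $C_\psi$ and $C$ agree at $y_i'$ and $y_i''$, so $\psi$ stays valid. The final $\psi$ contains $\phi'[Z\cup\{z\}]$. Hence, with overall probability at least $2c$, we do not abort and $\phi'[Z\cup\{z\}]$ is valid.

*Forbidden configurations.* A member $P$ of $\mathcal B$ inside $\phi'[Z\cup\{z\}]$ uses a vertex moved by $\pi$, and $P\pi^{-1}\subseteq\phi$. If $z=x$, then $\pi$ is independent of $\phi$, so (4) bounds the probability that such a $P$ exists by $4\Delta^2\varepsilon$.

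If $z=v$, sum over the $m_a$ possible values of $x$. When $P$ does not use $v$, the further condition $\phi(x)=v$ contributes a factor $M/m_a$ in (4). When $P$ uses $v$, it determines $x'$, which contributes a factor $1/m_a$. The total is at most $4\Delta^2M\varepsilon+\varepsilon\le c$.

Thus $\phi'\in\Omega(Z\cup\{z\})$ with probability at least $c$. Finally, $\phi'$ equals any fixed bijection with probability at most $1/|\Omega(Z)|$. This is clear if $z=x$. If $z=v$, there are $m_a$ values of $x$, but the fixed bijection determines $x'$. This proves (3). ∎

## 5. Counting between a random graph and a dense graph

A *template* is a graph $T$ of maximum degree at most $\Delta$, with a partition $V(T)=X\cup Y$ and a proper colouring $\chi:T[Y]\to[r]$. We require that $X$ is independent, that $|X|\le\Delta$, and that every vertex of $Y$ has a neighbour in $X$. Let $Y_1$ be the set of vertices of $Y$ with fewer than $\Delta$ neighbours in $X$. All edges of $T[Y]$ lie inside $Y_1$.

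Given graphs $G,J$ on $V$ and disjoint sets $V_1,\dots,V_r$, a *good copy* of $T$ is an injection $\psi:V(T)\to V$ such that:

- $\psi(y)\in V_{\chi(y)}$ for all $y\in Y$;
- edges between $X$ and $Y$ go to $G$, and edges inside $Y$ go to $J$;
- $|J(\psi(A))\cap V_j|\ge(d/4)^\Delta|V_j|$ for all $j$ and all $A\subseteq Y_1\setminus\chi^{-1}(j)$ with $|A|\le\Delta$.

**Lemma 7.** *For all $r,\Delta,d,\alpha$ there is $\varepsilon>0$ such that for every $\kappa>0$ there are $c,C_1>0$ with the following property. If $p\le n^{-\eta}$, then a.a.s. the following holds for all $G\subseteq\Gamma=G(n,p)$, all graphs $J$ on $V$, and all templates $T$.*

*Let $S,V_1,\dots,V_r$ be disjoint, with $|S|=\sigma\ge C_1p^{-2}$ and $\kappa n\le m\le|V_j|\le2m$. Suppose all pairs $(V_j,V_{j'})$ are $(\varepsilon,d)$-dense in $J$, and every vertex of $S$ has at least $\alpha pm$ $G$-neighbours in each $V_j$. Suppose also that*
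$$\sigma^{a-1}n^{b-1}(p\sigma/n)^{b'}p^{e-1}\ge C_1\tag{5}$$
*for every subgraph of $T[X,Y]$ with $e\ge2$ edges and no isolated vertices. Here $a,b,b_1$ are its numbers of vertices in $X,Y,Y_1$, and $b'=\max(b_1-1,0)$.*

*Then there are at least $c\sigma^{|X|}n^{|Y|}p^{e(X,Y)}$ good copies with $\psi(X)\subseteq S$.*

*Proof.* Isolated vertices of $X$ can be placed last, so assume there are none and that $Y\ne\emptyset$. There are too many graphs $J$ for a union bound. We therefore pass to small subsets, an idea also used for regularity inheritance in [3].

*Cells.* Let $M=\lceil1000r^2m/(\alpha p\sigma)\rceil$ and $\ell=m/M=\Theta(p\sigma)$. Then $\ell\ge n^{\eta/2}$, and $p\ell$ is large when $C_1$ is large. Let $\varepsilon_1$ be small in terms of $r,\Delta,d,\alpha$, and take $\varepsilon$ from (T4).

A *cell system* consists of the set $S$, disjoint sets $V_{j,i}$ for $j\in[r]$ and $i\in[M]$, and a graph on each cell $\bigcup_jV_{j,i}$. We require that $\ell/2\le|V_{j,i}|\le3\ell$, and that all pairs within a cell are $(\varepsilon_1,d/2)$-dense. Put $V_j=\bigcup_iV_{j,i}$ and $B=\alpha p\sigma m$. Since $B\gg n\log n$, the number of cell systems is at most
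$$\exp\big(O(n\log n)+9r^2m\ell\big)\le e^{B/100}.$$

Fix a cell system. A *cellular copy* is an injection $\psi$ with $\psi(X)\subseteq S$ and $\psi(y)\in V_{\chi(y)}$, which embeds $T[Y_1]$ in the graph of a single cell $i$. We also require that each set $\psi(A)$ as above has at least $(d/2)^\Delta|V_{j,i}|$ common neighbours in $V_{j,i}$.

Let $\mathcal K$ be the hypergraph on $E=S\times\bigcup_jV_j$ whose edges are the images of $E(T[X,Y])$ under cellular copies. Each edge comes from $O(1)$ copies, and $e(\mathcal K)=O(Q)$, where
$$Q=\sigma^{|X|}m^{|Y|}M^{-\max(|Y_1|-1,0)}.$$

*Supersaturation.* For $E'\subseteq E$, call $(w,i)\in S\times[M]$ *$E'$-rich* if $w$ has at least $\alpha\ell/100$ $E'$-neighbours in each $V_{j,i}$. We claim that if at least half the pairs are $E'$-rich, then $E'$ spans $\Omega(Q)$ edges of $\mathcal K$.

For uniform $\mathbf w\in S^X$, $w\in S$, $i\in[M]$ and $v_j\in V_{j,i}$, Jensen's inequality gives
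$$\mathbb E_{\mathbf w,i}\prod_j\frac{|E'(\mathbf w)\cap V_{j,i}|}{|V_{j,i}|}=\mathbb E_{i,v_1,\dots,v_r}\Pr_w(wv_j\in E'\text{ for all }j)^{|X|}\ge\Big(\tfrac12\big(\tfrac\alpha{300}\big)^r\Big)^\Delta=:3\alpha_1.$$
So, for at least an $\alpha_1$ fraction of the tuples $\mathbf w$, there are at least $\alpha_1M$ cells in which all $r$ ratios are at least $\alpha_1$. Almost all tuples have distinct entries.

In each such cell, embed $Y_1$ greedily into the sets $E'(\mathbf w)\cap V_{j,i}$. At each step exclude the $O(\varepsilon_1\ell)$ vertices that would shrink a relevant common neighbourhood, in one of these sets or in some $V_{j,i}$, to less than $d/2$ times its size. This leaves $\Omega(\ell)$ choices per vertex. Each vertex of $Y\setminus Y_1$ has $\Omega(m)$ choices. The claim follows. Taking $E'=E$ shows that $e(\mathcal K)=\Theta(Q)$.

*Containers.* A given image of a subgraph with parameters $a,b,b'$ extends to $O(Q\sigma^{-a}m^{-b}M^{b'})$ cellular copies. By (5), we may therefore apply (T2) with $\tau=\zeta p$ for any fixed small $\zeta>0$, provided $C_1$ is large. We choose the parameter $\varepsilon$ of (T2) so that, for every container $E'$, fewer than half the pairs are $E'$-rich.

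For each pair $(w,i)$ that is not $E'$-rich, take the $E'$-edges from $w$ to one deficient set $V_{j,i}$. This gives a set $E''$, determined by $E'$, with $p|E''|\le B/100$.

Call $G$ *evenly split* if, for at least $90\%$ of the pairs $(w,i)$, the vertex $w$ has at least $\alpha p\ell/2$ $G$-neighbours in each $V_{j,i}$. If $G$ is evenly split and $G\cap E\subseteq E'$, then
$$|G\cap E''|\ge0.4\,\sigma M\cdot\alpha p\ell/2=B/5.$$
For small $\zeta$, at least $B/10$ of these edges lie outside the fingerprint. By Chernoff's bound, $\Gamma$ has that many such edges with probability at most $e^{-B/10}$, independently of whether it contains the fingerprint.

By (1), the expected number of fingerprints contained in $\Gamma$ is at most $e^{B/100}$. We take a union bound over cell systems, templates, $\sigma$ and $m$. It shows that a.a.s., for every cell system, every evenly split $G\subseteq\Gamma$ spans $\Omega(p^{e(X,Y)}Q)$ edges of $\mathcal K$.

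*Averaging.* Now let $G,J,S,V_1,\dots,V_r$ be given. Assign each vertex independently to a uniformly random cell. With probability at least $1/2$, all of the following hold.

- The induced subgraphs of $J$ form a cell system, by Chernoff's bound and (T4).
- $G$ is evenly split, by Chernoff's bound and Markov's inequality, since $p\ell$ is large.
- Every common $J$-neighbourhood of at most $\Delta$ vertices with density below $(d/4)^\Delta$ in $V_j$ has density below $(d/2)^\Delta$ in every $V_{j,i}$, by Chernoff's bound.

In this case $\Omega(p^{e(X,Y)}Q)$ good copies have $\psi(Y_1)$ inside one cell. A fixed good copy has this property with probability $M^{-\max(|Y_1|-1,0)}$. Taking expectations proves the lemma. ∎

We need two inequalities about the vicinity of an anchor.

**Lemma 8.** *Let $\Delta\ge3$, let $H$ have maximum degree at most $\Delta$, let $x$ lie in no triangle, and put $X=N(x)$. Let $F\subseteq H$ have $e$ edges, $a$ vertices in $X$, and $b$ vertices outside $X\cup\{x\}$.*

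- *(i) If $b\ge2$, then $2(e-1)\le(\Delta+3)(a+b-2)$.*
- *(ii) Suppose $a,b\ge1$ and every edge of $F$ joins $X$ to one of the $b$ outside vertices. Let $b_1$ of these have fewer than $\Delta$ $H$-neighbours in $X$, and put $b'=\max(b_1-1,0)$. Then $2(a+e-2+2b')\le(\Delta+3)(a+b-2)$.*

*Proof.* (i) We have $2e\le a+\Delta(a+b)$, which suffices if $2a+3b\ge2\Delta+4$. Otherwise $\Delta+3\ge a+3(b+1)/2$. Since $X$ is independent, $e\le a+ab+\binom b2$. The right side minus the left side is then at least
$$a^2+\tfrac12ab+\tfrac12b^2-\tfrac52a-\tfrac12b-1\ge a^2-\tfrac32a\ge-\tfrac12.$$
This difference is an integer, so it is nonnegative.

(ii) We must show that $\Phi=(\Delta+1)(a-1)+(\Delta+3)(b-1)-4b'-2(e-1)$ is nonnegative. We use $b'\le b-1$ in three cases.

- If $b\ge\Delta$, then $e\le a(\Delta-1)$ gives $\Phi\ge(\Delta-a)(\Delta-3)+2$.
- If $b<\Delta$ and $a=\Delta$, then $e\le\Delta b-b'$ gives $\Phi\ge(\Delta-1)(\Delta-b)$.
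- If $a,b<\Delta$, then $e\le ab$ gives $\Phi\ge(\Delta-1)(a-1)+(\Delta-3)(b-1)-2(a-1)(b-1)$. This is affine in each variable and nonnegative at the corners of $[1,\Delta-1]^2$. ∎

## 6. Proof of Theorem 5

Put $t_1=\lceil8\Delta^3/\eta\rceil$, $t=\lceil10t_1/\eta\rceil$ and $L=t+r^2+5$. Choose $K_0\ge4$ so large that every estimate $a\lesssim b$ below implies $a=o(\lambda b)$. Then choose constants in the following order.

1. Take $d$ from (T3) with $\gamma/8$.
2. Take $\varepsilon$ so that $2\varepsilon$ suffices for Lemma 6 with density $d'=(d/8)^\Delta$, and for Lemma 7 with $d$ and $\alpha=\gamma/8$.
3. Take $k_0$ from (T3), put $\kappa=1/(4k_0r)$, and take $c,C_1$ from Lemma 7.
4. Take $\xi$ sufficiently small, then $\beta$ and $\rho$ sufficiently small, and finally $C$ sufficiently large.

Put $p_0=\rho p$. Suppose that $H$ satisfies the hypotheses and that an $(r,\gamma)$-subgraph $G$ of $\Gamma=G(n,p)$ is $H$-free. We derive a contradiction from properties that $\Gamma$ has a.a.s.

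### Step 1. A dense model

Keep each edge of $\Gamma$ independently with probability $\rho$. The resulting graph $\Gamma_0$ is distributed as $G(n,p_0)$. So a.a.s. $\Gamma$ is such that $\Gamma_0$ satisfies Lemmas 4 and 7 with conditional probability at least $1/2$. By Chernoff's bound, given $G$ we can fix such a $\Gamma_0$ for which $G_0=G\cap\Gamma_0$ has minimum degree at least $(1-1/r+\gamma/2)p_0n$. Note that $e(G_0)\le\rho pn^2$.

**Claim 1.** *There are a graph $J$ on $V$ and a family $\mathcal F$ of subgraphs of $K_n$, called conflicts, with the following properties.*

- *(i) All but $\xi n/2$ vertices have $J$-degree at least $(1-1/r+\gamma/4)n$.*
- *(ii) Conflicts are nonempty, have no isolated vertices and no edges of $G_0$, and satisfy $\sum_{F\in\mathcal F}q^{e(F)}\le qn^2/\lambda^5$.*
- *(iii) Every copy of $H$ in $G_0\cup J$ contains a conflict.*

*Proof.* The set $E(G)$ is independent in the hypergraph $\{E(H')\setminus E(G_0):H'\cong H\}$ on $E(K_n)$. Apply (T1) with $p/\lambda$ in place of $q$ and with $\delta=1/\log n$. We get a container $J_0\supseteq G$ determined by $H$, $G_0$ and a set $T\subseteq E(G)$ of size $o(pn^2)$.

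The covering family has $o(n^2)$ singletons. Delete these edges from $J_0$ to get $J$. Let $\mathcal F$ consist of the other members that avoid $G_0$. Then (iii) holds. So does (ii), because $q=\lambda^{-5}(p/\lambda)$ and every conflict has at least two edges.

For (i), it suffices to rule out a set $A$ of $\xi n/4$ vertices with $J_0$-degree below $(1-1/r+\gamma/2)n$. We may take $A$ to be determined by $(H,G_0,T)$. Since $G\subseteq J_0$ and $\rho$ is small, the degree sum of $A$ in $(\Gamma\cap J_0)\setminus(G_0\cup T)$ exceeds its mean by at least $\gamma pn|A|/4$.

For a fixed triple, this has probability at most $e^{-\zeta pn^2}$ with $\zeta=\zeta(\gamma,\xi)>0$, independently of the event $G_0\cup T\subseteq\Gamma$. By (1), the union bound over all triples is at most
$$e^{O(n\log n)}\sum_{j\le2\rho pn^2}\binom{n^2}j(3p)^je^{-\zeta pn^2}=o(1).\qquad\blacksquare$$

We shall contradict (iii). Call a conflict *small* if it has at most $t$ edges, and *large* otherwise.

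### Step 2. Exceptional vertices

Let $U$ consist of the low-degree vertices in Claim 1(i), together with the vertices $v$ for which
$$\sum_{F\text{ small},\ v\in V(F)}q^{e(F)}>qn/\lambda^3.\tag{6}$$
By Claim 1, $|U|\le\xi n$. Apply (T3) to $J-U$, obtaining $R$ and clusters $V_a$.

A vertex is *attached* to a row if it has at least $(\gamma/4)p_0|V_a|$ $G_0$-neighbours in every cluster $V_a$ of that row. Suppose a vertex obeys the bound of Lemma 4(b) for $U$ and for all clusters, but is attached to no row. Then its $G_0$-degree is at most $(1-1/r+\gamma/4+(kr+3)\xi)p_0n$, which is impossible. So all but $O(p^{-1}\log n)$ vertices are attached to some row.

For a graph $F'$ and $A\subseteq V(F')$, let $F'*A$ be $F'$ with a new vertex joined to $A$. For $A\subseteq V$ with $1\le|A|\le\Delta$ put
$$\varphi(A)=\sum_{F\text{ small}}\ \sum_{F'}\frac{q^{e(F)}}{\mu(F')}.$$
The inner sum is over the components $F'$ of $F$ that contain $A$ and for which $F'*A$ embeds in $H$. Call $A$ *safe* if $\varphi(A)\le\lambda^{-3}n^{-|A|}$.

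**Claim 2.** *For each $j\le\Delta$, fewer than $s$ vertices have more than $(p_0n)^j/\log n$ unsafe $j$-sets in their $\Gamma_0$-neighbourhood.*

*Proof.* Each component counted in $\varphi(A)$, with $|A|=j$, satisfies
$$1/\mu(F')\le\min(1,sp^j)/(qn^2).$$
For $j\le2$ this follows from (2) and $sp^2\ge1$. For $j\ge3$, use (2) and apply (H2) to $F'*A$. By Claim 1(ii), the number $h_j$ of unsafe $j$-sets is therefore $O(\lambda^{-2})\min(n^j,s(pn)^j)$.

Suppose a set $S$ of $s$ vertices contradicts the claim. Count pairs of a vertex of $S$ and an unsafe $j$-set in its neighbourhood. Cauchy–Schwarz and Lemma 4(a) give
$$\Big(\frac{s(p_0n)^j}{\log n}\Big)^2\le h_j\sum_{u,u'\in S}|\Gamma_0(\{u,u'\})|^j\le h_j\cdot O\big(s(pn)^j+s^2(p^2n)^j\big)=O(\lambda^{-2})s^2(pn)^{2j},$$
a contradiction. ∎

From now on, good copies are taken with respect to $G_0$ and $J$. Call $u\in U$ *ordinary* if:

- it is not one of the exceptions in Claim 2;
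- it is attached to a row $i(u)$;
- for every template with $|X|=1$, at least $c(p_0n)^{|Y|}$ good copies in row $i(u)$ send $X$ to $u$.

The other vertices of $U$ are *special*.

For $|X|=1$, condition (5) reads $(p_0^2\sigma)^{b-1}\ge C_1$. So by Lemma 7, for each row and each template, fewer than $C_1p_0^{-2}$ attached vertices of $U$ have too few good copies. Hence there are at most $C_2s$ special vertices, where $C_2$ does not depend on $C$.

In case (H3)(b) we have $p\ge n^{-2/7}$, so $s=o(pn)$. For each special $u$ we can then choose a row $i(u)$ and a set $S_u\subseteq N_{G_0}(u)$ of $p_0n/(4k)$ non-special vertices attached to that row. In case (H3)(a), choose $i(u)$ arbitrarily for special $u$.

### Step 3. Assigning $H$ to clusters

Fix a proper $r$-colouring $\chi$ of $H$. Two ordered $r$-cliques of $R$ are *close* if they differ in at most one coordinate. Suppose each $x\in V(H)$ is given an ordered clique $Q(x)$, and adjacent vertices get close cliques. Then $f(x)=Q(x)_{\chi(x)}$ defines a homomorphism $H\to R$.

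Any two ordered cliques $(a_j)$ and $(b_j)$ are joined by a walk of at most $r^2$ steps between close cliques. To see this, note that any $r$ vertices of $R$ have a common neighbour. For $j=r,\dots,1$, replace each $a_i$ with $i<j$ in turn by a common neighbour of $b_j$ and the other $r-1$ entries, and then replace $a_j$ by $b_j$.

Cut the bandwidth order into intervals of length $\sqrt\beta n$, the first and last possibly shorter. Call a vertex *deep* if it is more than $(L+r^2)\beta n$ positions from every cut. All but $O(\sqrt\beta n)$ vertices are deep. By averaging over the offset of the cuts, we may assume that at least half the anchors are deep.

Give each interval an independent random row, with probability proportional to the total size of its clusters, ordered by a uniformly random cyclic shift. By Chebyshev's inequality, some outcome assigns $|V_a|\pm3\xi n$ vertices to every $a$. After each cut, use $r^2$ consecutive segments of $\beta n$ vertices to walk from the previous clique to the new one. Now adjacent vertices have close cliques, and $Q$ is constant on $N^L[x]$ for every deep $x$.

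Greedily choose deep *roots* $x_u$, for $u\in U$, at pairwise distance greater than $2L$, with $x_u$ an anchor whenever $u$ is special. This is possible because $C$ is large and $\xi$ is small. On $N^3[x_u]$, reset $Q$ to row $i(u)$ in its natural order. Use the next $r^2$ distance layers to walk back to the old value. The resulting homomorphism $f$ satisfies
$$\big||f^{-1}(a)|-|V_a|\big|\le\sqrt\xi\,n/2\quad\text{for all }a.\tag{7}$$

### Step 4. Placements

The *core* $Z_u$ is $\{x_u\}$ if $u$ is ordinary, and $N^1[x_u]$ if $u$ is special. Let $Y_u$ be the set of outside neighbours of $Z_u$, and let $B_u=Z_u\cup Y_u$ be the *block* of $u$. Let $T_u$ be the graph on $B_u$ formed by the edges that meet $Z_u$.

We define a set of *placements* of $B_u\setminus\{x_u\}$, with $x_u$ understood to go to $u$. Let $\psi_u$ be a uniformly random placement, independently for each $u\in U$.

**Ordinary $u$.** Use the template $H[B_u]$ with $X=\{x_u\}$. The placements are the good copies in row $i(u)$ that send $x_u$ to $u$ and whose image of $Y_u$ contains no unsafe set. There are at least $(c/2)(p_0n)^{|Y_u|}$ of them. This gives:

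- **(M1)** The probability that $j\ge1$ given vertices have prescribed images is at most $(2^{\Delta+1}/c)(p_0n)^{-j}$. It is zero unless these images form a safe subset of $N_{\Gamma_0}(u)$.

**Special $u$.** If $x_u$ is isolated, the only placement is the empty one. Otherwise we are in case (H3)(b). Use the template $H[B_u]-x_u$ with $X=N(x_u)$. The placements are the good copies with $X$ sent into $S_u$ and with $V_j=V_{(i(u),j)}\setminus S_u$.

We check that Lemma 7 applies. Removing $S_u$ costs each of its vertices at most $2p_0^2n$ neighbours. Since $\sigma=\Theta(pn)$, Lemma 8(ii) shows that the left side of (5) is
$$\Theta\big(n^{a+b-2}p^{a+e-2+2b'}\big)=\Omega\big((np^{(\Delta+3)/2})^{a+b-2}\big)\to\infty.$$
So there are $\Omega(n^{v(T_u)-1}p_0^{e(T_u)})$ placements. Lemma 4(c) now gives:

- **(M2)** The probability that $Y'\subseteq B_u\setminus\{x_u\}$ has prescribed images is $\lesssim\max_Wn/\mu(T_u[W])$, where $Y'\cup\{x_u\}\subseteq W\subseteq B_u$.

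Write $\mu(T_u[W])/n$ as a product over $W\setminus\{x_u\}$, sharing each edge between $X$ and $Y_u$ equally between its ends. Every factor is at least $nq^{(\Delta+1)/2}\ge1$. Let $d_u(y)$ be the number of neighbours of $y$ in $Z_u$. We obtain:

- **(M3)** For $Y'\subseteq Y_u$, the probability in (M2) is $\lesssim\prod_{y\in Y'}n^{-1}q^{-d_u(y)/2}$.

### Step 5. The weight of the conflicts

A *term* $\tau$ records one way in which a conflict could appear. It consists of a conflict $F$ avoiding $U$, an embedding $\iota:F\to H$, and a pattern $P_\tau$ prescribing $\psi_u$ for all $u$ in some set $I\subseteq U$. For each $u\in I$ we require that:

- $\iota(F)$ meets $Y_u$ and avoids $Z_u$;
- the prescribed placement sends $\iota(v)$ to $v$ whenever $\iota(v)\in Y_u$.

Such a vertex $v$ is *bound* to $u$. The other vertices of $F$ are *free*. If there are $n_\tau$ free vertices, put
$$g(\tau)=(\log n/n)^{n_\tau},\qquad w(\tau)=3^{|I|}\Pr(P_\tau)\,g(\tau).$$
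The term *involves* each $u\in I$, each free vertex $v$, and each $\iota(v)$ with $v$ free. The *load* of $z\in V\sqcup V(H)$ is the total weight $w$ of the terms involving $z$.

**Claim 3.** *The terms with a large conflict have total weight at most $n^{-2}$. Every load is at most $\lambda^{-2}$.*

*Proof.* For fixed $(F,\iota,I)$, the total weight is at most $(3\log n)^{v(F)}$ times
$$n^{-n_\tau}\prod_{u\in I}\Pr\big(\psi_u(\iota(v))=v\text{ for all }v\text{ bound to }u\big).\tag{8}$$

*Small conflicts.* Each component of $\iota(F)$ meets at most one block. Merge the components bound to the same special vertex into one *piece*, and let each other component be a piece by itself. There are $O(1)$ possible divisions into pieces. By (M1), the quantity (8) is at most a constant times a product with one factor per piece. Consider a piece $F'$ with $v$ vertices and $e$ edges.

(a) *No vertex is bound.* The factor is $n^{-v}\le q^e/(qn^2)$, by (2). There are $O(n)$ embeddings of the piece, and $O(1)$ of them cover a given vertex of $H$.

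(b) *A set $A$ of $j$ vertices is bound to an ordinary $u$.* Given $u$ and $A$, there are $O(1)$ embeddings, each with factor $p^{-j}n^{-v}$. Here $A$ must be a safe subset of $N_{\Gamma_0}(u)$, so Lemma 4(c) leaves $\lesssim1+np^j$ choices of $u$. By (2), the sum of the factors is
$$\lesssim q^e\Big(\frac n{\mu(F'*A)}+\frac n{\mu(F')}\Big)\le\frac{2q^e}{qn}.$$

(c) *The piece is bound to a special $u$.* Given $u$, there are $O(1)$ embeddings. By (M2), each has factor $\lesssim q^en/\mu(F^+)$, where $F^+=\iota(F')\cup T_u[W]$ for some $W$. The graph $F^+$ contains $x_u$ and at least two vertices outside $Z_u$. Lemma 8(i) therefore gives $\mu(F^+)\ge qn^3$, so the factor is $\lesssim q^e/(qn^2)$. There are at most $n$ choices of $u$.

In every case the factors of a piece sum to $\lesssim q^e/(qn)$, and in particular to at most $q^e$. We now bound the loads from small conflicts, using Claim 1(ii).

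- A special $u$ has load $\lesssim\sum_Fq^{e(F)}/(qn^2)\le\lambda^{-5}$, by (c).
- An ordinary $u$ has load $\lesssim\sum_Ap^{-|A|}\varphi(A)=O(\lambda^{-3})$, by (b). The sum is over the safe sets $A\subseteq N_{\Gamma_0}(u)$.
- A vertex of $V\setminus U$ has load $\lesssim\lambda^{-3}$, since it does not satisfy (6).
- For $x\in V(H)$, the terms in which $x$ lies in a piece of type (a) contribute $\lesssim\lambda^{-5}$. All other terms involve the unique $u$ whose block is within distance $t$ of $x$, so they contribute $\lesssim\lambda^{-3}$.

*Large conflicts.* Use (M1) and (M3). Up to a factor $(\log n)^{O(e(F))}$, the total weight for $(F,\iota,I)$ is at most a product with one factor per vertex, each factor at most $1$. The sum of these products over $\iota$ and $I$ is at most the product of the corresponding sums $\Sigma(F')$ over the components $F'$ of $F$. For a component with $v$ vertices and $e$ edges we show that
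$$\Sigma(F')\le q^en^{-\eta e/(2t_1)}.\tag{9}$$

Suppose first that $e\le t_1$. Cases (a) and (b) contribute $\lesssim q^e/(qn)$. If $F'$ is bound to a special $u$, then $2e+\sum d_u(y)\le\Delta v$, where the sum is over $y\in\iota(F')\cap Y_u$. So its factor is at most $q^e(nq^{\Delta/2})^{-v}\le q^{e+3}$. There are $O(p^{-2})$ such embeddings, which contribute $O(q^{e+1})$. As $q\le n^{-\eta}$, (9) follows.

Now suppose that $e>t_1$. Since the roots are far apart, $\iota(F')$ meets at most $1+2v/L$ blocks. By (H1) and $v\ge2e/\Delta$,
$$\Sigma(F')\le n(2\Delta)^v\,n^{-v+\Delta^2(1+2v/L)}\le q^en^{-\eta v/2},$$
and (9) follows again.

Thus the terms of a large conflict $F$ have total weight at most
$$(\log n)^{O(e(F))}q^{e(F)}n^{-5e(F)/t}\le q^{e(F)}n^{-4}.$$
Summing over $F$ completes the proof. ∎

### Step 6. Choosing the placements

A *collision* is a pattern prescribing two placements whose images intersect. Put $h(v)=\sum_u\Pr(v\in\operatorname{im}\psi_u)$. By (M1), (M2) and (2), every summand is $\lesssim1/(qn)$.

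Special vertices contribute nothing to $h(v)$ in case (H3)(a), and $\lesssim p^{-2}/(qn)=o(1)$ in case (H3)(b). Ordinary vertices contribute at most
$$(\Delta2^{\Delta+1}/c)\,|N_{\Gamma_0}(v)\cap U|/(p_0n).$$
By Lemma 4 this is always $O(1/c)$, and it is $O(\xi/c)$ for all but $p_0^{-1}\log n$ vertices $v$. So the collisions using a given $u$ have total probability at most
$$\sum_v\Pr(v\in\operatorname{im}\psi_u)\,h(v)\le O(\xi/c)+o(1)\le1/16.$$

Call a nonempty pattern $Q$ *heavy* if
$$\sum_{\tau:\,P_\tau\supseteq Q}\Pr(P_\tau\setminus Q)\,g(\tau)>1/\lambda.$$
The sum of $2^{|Q|}\Pr(Q)$ over heavy patterns using $u$ is at most $\lambda$ times the load of $u$, hence at most $1/\lambda$. By (T5), we may condition on the event that no collision and no heavy pattern occurs.

For $z\in(V\setminus U)\sqcup V(H)$, let $\Lambda_z$ be the sum of $g(\tau)$ over the terms with a small conflict that involve $z$ and whose pattern occurs. These patterns have size at most $2t$. Expand $\mathbb E\Lambda_z^j$, for $j=\lceil\log n\rceil$, as a sum over sequences of $j$ terms. Only sequences whose union is consistent and contains no heavy pattern contribute. By (T5), the conditioning costs a factor at most $4^{tj}$.

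Given the earlier terms of a sequence, classify the next term by the intersection $Q$ of its pattern with their union. There are at most $(2tj+1)^{2t}$ possibilities for $Q$. Each contributes at most $1/\lambda$: for nonempty $Q$ because $Q$ is not heavy, and for empty $Q$ by Claim 3. Hence
$$\mathbb E\Lambda_z^j\le\big(4^t(2tj+1)^{2t}/\lambda\big)^j.$$
By Markov's inequality, with probability $1-o(1)$ we have $\Lambda_z\lesssim1/\lambda$ for all $z$. By (T5) and Claim 3, the sum of $g(\tau)$ over occurring terms with a large conflict has expectation at most $n^{-2}$.

We can therefore fix placements such that:

- **(P1)** their images are pairwise disjoint;
- **(P2)** every occurring term has a free vertex, since otherwise its pattern would be heavy;
- **(P3)** uniformly for $z\notin U$, the sum of $g(\tau)$ over occurring terms involving $z$ is $o(1)$.

### Step 7. Completing the embedding

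The placement of a special vertex may use an ordinary vertex $u$. In that case $u$ is already covered, and we discard its placement. For every other $u\in U$, retain the placement and send $x_u$ to $u$. By (P1) this gives an injection covering $U$. Every vertex of $U$ is the image of a vertex in a retained core, and every edge meeting a retained core is sent to $G_0$.

Let $H'$ be the unembedded part of $H$, and let $V_a'$ be the unused part of $V_a$. Then $v(H')=\sum_a|V_a'|$. By (7), the class sizes of $f$ on $H'$ are within $\sqrt\xi n$ of the numbers $|V_a'|$. We now make them equal.

Write $a\to b$ if $b$ is adjacent in $R$ to all the other vertices of the row of $a$. In that case a deep vertex of class $a$, at distance more than $L$ from all roots, can be reassigned to $b$. This digraph is strongly connected. Indeed $(i,j)\to(i\pm1,j)$, and every $b$ is adjacent to an entire row because $\delta(R)>(r-1)k$. So at most $(kr)^2\sqrt\xi n$ reassignments, made at distinct pairwise non-adjacent vertices, give exactly the required sizes.

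For $y\in V(H')$, let $I_y\subseteq V'_{f(y)}$ be the set of common $J$-neighbours of the images of its embedded neighbours. Since placements are good copies and $\xi$ is small, $|I_y|\ge d'|V'_{f(y)}|$. Only $O((\sqrt\xi+\sqrt\beta)n)$ vertices are not plain, and only $O(\xi n)$ vertices have been removed from the clusters. Thus hypotheses 1–3 of Lemma 6 hold with $2\varepsilon$ and $d'$.

For each occurring term, consider the partial injection $\{(\iota(v),v):v\text{ free}\}$. Let $\mathcal B$ consist of those that are class-respecting maps from $H'$ into $\bigcup_aV_a'$. They are nonempty by (P2). Since $M/|V_a'|\le\log n/n$, the weight condition holds by (P3). Lemma 6 therefore completes our injection to an embedding $\phi$ of $H$ in $G_0\cup J$ that contains no member of $\mathcal B$.

By Claim 1(iii), $\phi(H)$ contains a conflict $F$. Put $\iota=\phi^{-1}|_{V(F)}$. Since $F$ has no isolated vertices and no edges of $G_0$, the graph $\iota(F)$ avoids all retained cores. In particular $F$ avoids $U$.

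Let $I$ be the set of retained $u$ for which $\iota(F)$ meets $Y_u$. Together with the chosen placements, $(F,\iota,I)$ defines an occurring term. Its free part is a member of $\mathcal B$ contained in $\phi$. This contradiction proves Theorem 5. ∎
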